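\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\title{Global smooth solutions to the two-dimensional Navier-Stokes equations with density-dependent viscosity for a dense set of large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the periodic two-dimensional incompressible Navier-Stokes equations with density-dependent viscosity and no external force. For every smooth positive viscosity law, we prove that the smooth initial data whose solutions remain smooth for all time are dense, in the $L^1\times L^2$ topology, among all data with bounded density and square integrable velocity. No smallness is required of the velocity, of the variation of the viscosity, or of its gradient. The initial density is found by a fixed point argument that flattens it along the particles which will later experience large strain. A partial regularity theorem for this fixed point problem allows us to remove its singular set.
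\end{abstract}

\section{Introduction}

On the torus $\T=\R^2/\mathbb Z^2$, an incompressible fluid with density $\rho$, velocity $u$ and pressure $P$ is governed by
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)-\dv(2\mu(\rho)Du)+\na P=0,\\
\dv u=0,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}
\end{equation}
Here $Du=\sym\na u=\frac12(\na u+\na u^T)$, and we assume that
\begin{equation}\label{law}
\mu\in C^\infty[0,\infty),\qquad \mu>0.
\end{equation}

If $\mu$ is constant, all smooth data with positive density give global smooth solutions (Ladyzhenskaya-Solonnikov \cite{LS}). Global well-posedness persists for bounded densities with vacuum (Danchin-Mucha \cite{DM19}).

If $\mu$ depends on $\rho$, Lions \cite{Li} constructed global weak solutions, and their regularity is a well-known problem. The global results in the literature rest on a smallness condition. Desjardins \cite{De} obtained $H^1$ bounds for the velocity when $\mu(\rho_0)$ is uniformly close to a constant. Under that hypothesis, Peng-Wang \cite{PW} recently proved positive-time $L^p$ bounds for $\na u$, with $p$ finite, together with decay rates. Such bounds do not propagate the smoothness of the density.

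Global strong solutions were obtained by Abidi-Zhang \cite{AZ} when the oscillation of $\mu(\rho_0)$ is small in terms of the data, and by Huang-Wang \cite{HW} when $\|\na\mu(\rho_0)\|_{L^q}$ is small. Small viscosity jumps are treated in \cite{PZ,GG}. Liao-Zimmermann \cite{LZ} allow large jumps with small velocity, and record the large-data problem as open. Yuan-Zhang-Zhou \cite{YZZ} solve that problem for a modified system, in which the viscous term is $\na^\perp(\mu(\rho)\operatorname{curl}u)$.

This paper shows that, for \eqref{NS} itself and with no smallness condition, global smooth solutions start arbitrarily close to every datum.

We first fix some notation. Functions on $\T$ are regarded as periodic on $\R^2$. We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, $B(x,r)$ for a disc, $B_r=B(0,r)$, and $(\na u)_{ij}=\partial_ju^i$. The mean over $B$ is $\avg_B$, and $\osc(g;B)=(\avg_B|g-\avg_Bg|^2)^{1/2}$. We denote by $M$ the Hardy-Littlewood maximal operator, and set $Q=\na\Delta^{-1}\dv$.

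\begin{theorem}\label{main}
Assume \eqref{law}. Let $\bar\rho>0$, let $0\le\tilde\rho_0\le\bar\rho$ be measurable, and let $\tilde u_0\in L^2(\T)$ be divergence-free. For every $\delta>0$ there are $\rho_0,u_0\in C^\infty(\T)$ with $0<\rho_0\le\bar\rho$, $\dv u_0=0$ and
\[
\|\rho_0-\tilde\rho_0\|_1+\|u_0-\tilde u_0\|_2\le\delta,
\]
for which \eqref{NS} has a global solution $(\rho,u,P)\in C^\infty(\T\times[0,\infty))$. Moreover, for some $\beta>0$,
\begin{equation}\label{decay}
\sup_{t\ge0}\|\na\rho(t)\|_\infty+\int_0^\infty e^{\beta t}\|\na u\|_{C^{1/4}}^2\,dt<\infty .
\end{equation}
\end{theorem}

\begin{remark}
The ratio $\max\mu(\tilde\rho_0)/\min\mu(\tilde\rho_0)$ and the size of $\tilde u_0$ are arbitrary, and $\tilde\rho_0$ may have jumps and vacuum. Thus any singularity of \eqref{NS} can be removed by an arbitrarily small change of the data in $L^p\times L^2$, for any $p<\infty$.
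\end{remark}

\begin{remark}
Only the initial data are perturbed. In Fursikov's density theorem for the three-dimensional Navier-Stokes equations \cite{Fu} one perturbs the force, which allows the flow to be corrected at every time. In Galeati's generic well-posedness theorem for the two-dimensional Euler equations \cite{Ga}, the density of globally smooth data is a classical input. Here it is the statement to be proved.
\end{remark}

\begin{remark}
Theorem \ref{main} does not decide whether every smooth datum gives a global smooth solution. It does not assert density in H\"older norms, and it covers only the periodic problem.
\end{remark}

Let us describe the proof. Let $X$ be the flow and let $\Gamma(a)=\na u(\cdot,X(\cdot,a))$ be the whole history of the velocity gradient along the particle $a$, measured in a weighted space $H=L^2_t$. Given a smooth density $\rho^\flat$ and a suitable constant $\rho_*$, we look for an initial density
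\begin{equation}\label{idea}
\rho_*+\theta\,(\rho^\flat-\rho_*),\qquad \theta(a)=\vartheta(a)\,\chi(|\Gamma(a)|_H),
\end{equation}
where $\chi$ decreases very slowly from $1$ to $0$. Since $\Gamma$ depends on $\theta$, this is a fixed point problem. By the energy inequality, $\chi(|\Gamma|_H)=1$ outside a small set. There are three further points.

First, the viscosity differs from $\mu(\rho_*)$ only on particles with bounded $|\Gamma|_H$. This suffices to close an estimate for the material derivative at any viscosity contrast (Lemma \ref{second}).

Second, because $\chi$ varies slowly, the stress is an almost monotone function of $\Gamma\in H$. The fixed point problem then behaves like a nonlinear elliptic system with values in $H$. It has compactness and $\ve$-regularity properties (Lemmas \ref{cacc} and \ref{dec}).

Third, the factor $\vartheta$ vanishes where $\ve$-regularity has not set in by a very small scale $R$. An ordinary cutoff could create new singular points. We take $\vartheta$ to be the logarithm of a maximal function, with small BMO norm. Such a cutoff does not destroy $\ve$-regularity, and the set it has to cover is small when $R$ is small.

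The material derivative estimate follows Hoff \cite{Ho}, with the Stokes splitting used in \cite{PW}. The blow-up method is that of partial regularity theory \cite{Ev,Si}. The cutoff relies on Coifman-Rochberg \cite{CR}, and the final stability estimate is of the Lagrangian type of \cite{DM12}.

Section \ref{s2} collects known results and introduces an approximate problem. Section \ref{s3} contains the a priori estimates, and Section \ref{s4} the proof of Theorem \ref{main}.

\section{Preliminaries}\label{s2}

Let $J_n$ be convolution with a nonnegative even mollifier of width $1/n$. Taking divergences shows that
\begin{equation}\label{Qid}
Q(v\cdot\na w)=Q(w\cdot\na v+v\dv w)\qquad\text{if }\dv v=0 .
\end{equation}

\begin{lemma}[\cite{DL,CD}]\label{DL}
A divergence-free field $v\in L^2(0,T;H^1)$ has a unique measure-preserving flow $X$, and bounded solutions of $\rho_t+v\cdot\na\rho=0$ are constant along it. If divergence-free $v_n$ are bounded in $L^2H^1$ and converge to $v$ in $L^2L^2$, their flows converge in measure, uniformly on $[0,T]$. Consequently $g\circ X_n^{\pm1}\to g\circ X^{\pm1}$ in $L^2L^2$ for each $g\in L^2L^2$. Finally,
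\[
\|[v\cdot\na,J_n]g\|_2\le C\|\na v\|_4\|g\|_4 .
\]
\end{lemma}

\begin{lemma}[\cite{GM}]\label{stokes}
Let $\nu$ be measurable and bounded between two positive constants. Let $u\in H^1(\T)$ solve $-\dv(2\nu Du)+\na P=f$, $\dv u=0$, with $\int P=0$. There are $p>2$ and $C$, depending only on these two constants, such that for $r\le1$
\begin{equation}\label{meyers}
\Big(\avg_{B(x,r)}|\na u|^p\Big)^{1/p}\le C\Big(\avg_{B(x,2r)}|\na u|^2\Big)^{1/2}+Cr^{1/2}\|f\|_4 .
\end{equation}
If $\nu\in C^{1/4}$, then, with $C$ depending also on $\|\nu\|_{C^{1/4}}$,
\begin{equation}\label{schauder}
\|\na u\|_{C^{1/4}}+\|P\|_{C^{1/4}}\le C(\|\na u\|_2+\|f\|_4).
\end{equation}
\end{lemma}

We also use the classical local theory. For strong solutions and their continuation see \cite{CK,HW}; higher regularity follows by differentiating the equations.

\begin{lemma}\label{local}
For smooth data with $\rho_0>0$ and a force $\rho h$ with $h$ smooth, \eqref{NS} has a unique local smooth solution. It continues smoothly as long as $\int_0^t\|\na u\|_\infty\,ds$, and hence $\|\na\rho\|_\infty$, stays bounded.
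\end{lemma}

The next lemma provides the cutoff.

\begin{lemma}\label{cut}
Let $\eta,R_0\in(0,1)$ and let $g:\T\to[0,1]$ be measurable. Set
\[
W(b)=\sup_{r\ge R_0}\avg_{B(b,r)}g,\qquad \vartheta[g]=\min\{1,\eta\log(1/W)\}\in[0,1].
\]
Then $\vartheta=\vartheta[g]$ has Lipschitz constant at most $2\eta/R_0$, and it depends continuously on $g$, from $L^1$ to $C(\T)$. It vanishes at $b$ if $g=1$ a.e. on $B(b,R_0)$. For an absolute constant $C_*$,
\begin{gather}
\osc(\vartheta;B(b,r))\le C_*\eta\min\{1,r/R_0\}\quad\text{for all }b,r,\label{bmo}\\
|\{\vartheta<1\}|\le C_*e^{1/\eta}\|g\|_1.\label{mass}
\end{gather}
\end{lemma}

\begin{pf}
Comparing nested discs gives $|\log W(b)-\log W(b')|\le2|b-b'|/R_0$. Also, $W$ depends on $g\in L^1$ in a Lipschitz way, in the uniform norm. Up to absolute factors, $W$ equals $M(g*1_{B_{R_0}}/|B_{R_0}|)$. The logarithm of a maximal function has BMO norm bounded by an absolute constant \cite{CR}. This and the John-Nirenberg inequality give \eqref{bmo}. The weak $(1,1)$ inequality gives \eqref{mass}.
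\end{pf}

From now on we fix smooth functions $\rho^\flat,u^\flat$ with $0<\rho_-\le\rho^\flat\le\rho_+$ and $\dv u^\flat=0$. Let $\rho_*$ minimize $\mu$ on $[\rho_-,\rho_+]$, and put
\[
\mu_*=\mu(\rho_*),\qquad \beta=\mu_*/(3\rho_+).
\]
To avoid compatibility conditions, we start the fluid from rest and accelerate it during a short time $\tau\in(0,1]$. The data in Theorem \ref{main} will be the state at time $\tau$. Let $\zeta(t)$ be smooth and nondecreasing, with $\zeta=0$ near $0$ and $\zeta=1$ for $t\ge\tau$, and set $h=\zeta'(t)u^\flat$. The approximate problem is
\begin{equation}\label{app}
\begin{cases}
\rho_t+v\cdot\na\rho=0,\qquad \dv u=0,\\
\rho\dot u=\mu_*\Delta u+\dv F-\na P+\rho h,\\
v=Ju,\quad F=2J(mDv),\quad m=\mu(\rho)-\mu_*\ge0,\\
u(0)=0,\qquad \rho_-\le\rho(0)\le\rho_+ .
\end{cases}
\end{equation}
Here $\dot u=D_tu$, $D_t=\partial_t+v\cdot\na$, and $J=J_n$ or $J=I$. For $J=I$ and $t\ge\tau$, this is \eqref{NS}.

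Let $H=L^2((0,\infty),e^{\beta t}dt)$, with scalar or matrix values and norm $|\cdot|_H$. For a Banach space $Z$ we define $H(Z)$ likewise. For $\theta\in[0,1]$ put
\[
\rho_\theta(a)=\rho_*+\theta(\rho^\flat(a)-\rho_*),\qquad m_0(a,\theta)=\mu(\rho_\theta(a))-\mu_*,\qquad \ell=1+\sup|\partial_\theta m_0| .
\]
Given $\lambda\ge1$, choose $\Lambda>\lambda$ and a smooth nonincreasing function $\chi$ such that
\begin{equation}\label{chi}
\chi=1\text{ on }[0,\lambda],\qquad \chi=0\text{ on }[\Lambda,\infty),\qquad s|\chi'(s)|\le\frac{\mu_*}{4\ell}.
\end{equation}
This is possible because $\int^\infty ds/s=\infty$. For $\vartheta\in[0,1]$ and $\Gamma\in H$ define
\[
\cP(a,\vartheta,\Gamma)=m_0\big(a,\vartheta\chi(|\Gamma|_H)\big)\sym\Gamma\in H.
\]
This map vanishes for $|\Gamma|_H\ge\Lambda$, and its first and second derivatives are bounded.

\begin{lemma}\label{mono}
$\big\langle\cP(a,\vartheta,\Gamma)-\cP(a,\vartheta,\Gamma'),\Gamma-\Gamma'\big\rangle_H\ge-\frac{\mu_*}4|\Gamma-\Gamma'|_H^2$.
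\end{lemma}

\begin{pf}
We may assume $0<|\Gamma'|_H\le|\Gamma|_H$. Let $c,c'\ge0$ be the two values of $m_0$. The difference equals $c\sym(\Gamma-\Gamma')+(c-c')\sym\Gamma'$. The first term contributes nonnegatively. By \eqref{chi},
\[
|c-c'|\,|\Gamma'|_H\le\frac{\mu_*}4|\Gamma'|_H\log\frac{|\Gamma|_H}{|\Gamma'|_H}\le\frac{\mu_*}4|\Gamma-\Gamma'|_H .
\]
\end{pf}

Finally, let $v$ be a velocity field with flow $X$, lifted to $\R^2$, and with $\na v\in H(L^2)$. For a label $a$ and $r>0$ we set
\begin{equation}\label{exc}
\begin{gathered}
\Gamma(a)(t)=\na v(t,X(t,a)),\qquad A(a,r)(t)=\avg_{B(X(t,a),r)}\na v(t),\\
e(a,r)=\big|\osc\big(\na v(t);B(X(t,a),r)\big)\big|_H,\qquad E(a,r)=\sup_{s\ge1}s^{-1/4}e(a,sr).
\end{gathered}
\end{equation}
Labels are always taken in the set of full measure on which $X(\cdot,a)$ is an integral curve. Comparing concentric discs gives
\begin{equation}\label{half}
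E(a,r/2)\le\max\{2^{-1/4}E(a,r),2e(a,r)\},\qquad |A(a,r/2)-A(a,r)|_H\le2e(a,r).
\end{equation}

\section{A priori estimates}\label{s3}

\subsection{Estimates for the velocity}

In this subsection $(\rho,u,P)$ solves \eqref{app} on $[0,T)$. We assume that, locally in time,
\begin{equation}\label{reg}
\rho\in W^{1,\infty}_{t,x},\qquad u\in L^2H^3,\qquad u_t\in L^2H^2\cap H^1L^2 .
\end{equation}
All constants are independent of $J$, $T$ and $\rho(0)$.

\begin{lemma}\label{energy}
There is $C_0$, depending only on $\mu,\rho_\pm,\rho^\flat,u^\flat$, such that
\begin{equation}\label{en}
\sup_t\|u\|_2^2+\int_0^Te^{3\beta t}\|\na u\|_2^2\,dt\le C_0.
\end{equation}
If $J=I$ and $T>\tau$, then
\begin{equation}\label{close}
\|\rho(\tau)-\rho^\flat\|_1+\|u(\tau)-u^\flat\|_2\le\|\rho(0)-\rho^\flat\|_1+C_0\sqrt\tau .
\end{equation}
\end{lemma}

\begin{pf}
We have
\[
\frac12\frac d{dt}\int\rho|u|^2+\mu_*\|\na u\|_2^2+2\int m|Dv|^2=\int\rho h\cdot u,
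\]
and $\int\|h\|_2\,dt=\|u^\flat\|_2$. This gives \eqref{en} without the weight. For $t\ge\tau$ the vector $\bar u=\int\rho u/\int\rho$ is constant, and $\int\rho|u-\bar u|^2\le\rho_+\|\na u\|_2^2$. The same identity for $u-\bar u$ then gives the weight.

For $J=I$, testing with $z=u-\zeta u^\flat$ yields
\[
\frac12\frac d{dt}\int\rho|z|^2=-2\int\mu(\rho)Du:Dz-\zeta\int\rho(u\cdot\na u^\flat)\cdot z\le C .
\]
Moreover $\frac d{dt}\|\rho-\rho^\flat\|_1\le\|u\cdot\na\rho^\flat\|_1\le C$. Hence \eqref{close} holds.
\end{pf}

The next lemma replaces smallness of $m$ by a bound along the particles that carry $m$.

\begin{lemma}\label{second}
Suppose that $\int_0^T|\na v(t,X(t,a))|^2dt\le N^2$ for every $a$ with $m(0,a)\ne0$. Then
\begin{equation}\label{sec}
\sup_t\|\na u\|_2^2+\int_0^Te^{3\beta t}\big(\|\na u\|_4^4+\|\dot u\|_{H^1}^2\big)dt\le C(N,\tau).
\end{equation}
\end{lemma}

\begin{pf}
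If $T>\tau$, we pass to the frame moving with velocity $\bar u$. This does not change $\na u$ or $\dot u$. With $\omega=\|\na u\|_2^2+1_{[0,\tau]}$, Lemma \ref{energy} then gives
\[
\|u\|_4^4\le C\omega,\qquad \int_0^Te^{3\beta t}\omega\,dt\le C.
\]
Put $Z=\|\na u\|_4$, $V=Q\dot u=Q(v\cdot\na u)$ and $U=\dot u-V$, so that $\dv U=0$. We have
\[
\|V\|_2\le\|u\|_4Z,\qquad \|\na V\|_2\le CZ^2,\qquad \|u_t\|_2\le\|U\|_2+2\|u\|_4Z .
\]
By \eqref{Qid}, $V_t=Q(v_t\cdot\na u+u_t\cdot\na v)$. Therefore
\begin{equation}\label{DV}
\|D_tV\|_{4/3}\le C(\|U\|_2Z+\|u\|_4Z^2).
\end{equation}

As in \cite{PW}, split $(u,P)=(u_1,P_1)+(u_2,P_2)$ into solutions of Stokes systems,
\[
-\mu_*\Delta u_1+\na P_1=\rho(h-\dot u),\qquad -\mu_*\Delta u_2+\na P_2=\dv F .
\]
Then $\|\na u_2\|_q+\|P_2\|_q\le C\|F\|_q\le C\|\na u\|_q$ for $q=2,4$, and
\begin{equation}\label{P1}
\|\na^2u_1\|_2+\|\na P_1\|_2\le C(1_{[0,\tau]}+\|U\|_2+\|u\|_4Z).
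\end{equation}
Let $y=\int\rho|U|^2+\|\na u\|_2^4$. Since $\|\na u_1\|_4^4\le C\|\na u\|_2^2\|\na^2u_1\|_2^2$, Young's inequality gives
\begin{equation}\label{Z}
Z^4\le C\|F\|_4^4+C\omega(1+y).
\end{equation}

With $\sigma=2\mu_*Du+F-PI$, applying $D_t$ to the momentum equation gives
\[
\rho D_t\dot u=\dv(D_t\sigma-\sigma\na v^T)+\rho D_th .
\]
We have $D_tm=0$ and $D_t\na u=\na\dot u-\na u\na v$. Thus, by Lemma \ref{DL},
\begin{equation}\label{comm}
\|D_t\na u-\na U\|_2+\|D_tDv-JDU\|_2+\|D_tF-2J(mJDU)\|_2\le CZ^2 .
\end{equation}
We test with $U$. The term $D_tP$ drops out, $\int J(mJDU):\na U\ge0$, and
\[
\int P_1\na v^T:\na U=-\int\na P_1\cdot(U\cdot\na v).
\]
By \eqref{DV}, \eqref{P1} and \eqref{comm},
\begin{equation}\label{U1}
\frac12\frac d{dt}\int\rho|U|^2+\mu_*\|\na U\|_2^2\le CZ^2\|\na U\|_2+C\big(1_{[0,\tau]}(1+Z)+\|U\|_2Z+\|u\|_4Z^2\big)\|U\|_4 .
\end{equation}
Since $\|U\|_4^2\le C\|U\|_2\|U\|_{H^1}$, for any $\epsilon>0$ the right side is at most
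\[
\epsilon\|\na U\|_2^2+C_\epsilon\big(Z^4+\omega(1+y)+\|U\|_2^2+\|U\|_2^3\big).
\]
Testing the momentum equation itself with $U$ gives
\[
\|U\|_2^2\le C\big(1_{[0,\tau]}+\|u\|_4^2Z^2+\|\na u\|_2\|\na U\|_2\big).
\]
Using this inequality, and also its product with $\|U\|_2$, we find for any $\epsilon'>0$
\begin{equation}\label{U2}
y+\|U\|_2^2+\|U\|_2^3\le\epsilon'\|\na U\|_2^2+C_{\epsilon'}\big(Z^4+\omega(1+y)\big).
\end{equation}
Moreover $\frac d{dt}\|\na u\|_2^4\le C\|\na u\|_2^3(\|\na U\|_2+Z^2)$ by \eqref{comm}. Combining these estimates with \eqref{Z},
\[
y'+3\beta y+c\|\na U\|_2^2+Z^4\le C\|F\|_4^4+C\omega(1+y),\qquad y(0)=0 .
\]
Gronwall's inequality gives, for $T'<T$,
\[
\mathcal W:=\sup_{t\le T'}e^{3\beta t}y+\int_0^{T'}e^{3\beta t}(\|\na U\|_2^2+Z^4)\,dt\le C+C\int_0^{T'}e^{3\beta t}\|mDv\|_4^4\,dt .
\]

We estimate the last integral in Lagrangian variables. By the hypothesis, $Dv(0)=0$, \eqref{en} and \eqref{comm}, it is at most
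\begin{align*}
CN^2\int_{\T}\sup_{t\le T'}e^{3\beta t}|Dv(t,X(t,a))|^2da
&\le CN^2\int_0^{T'}e^{3\beta t}\big(\|Dv\|_2^2+\|Dv\|_2\|D_tDv\|_2\big)dt\\
&\le CN^2(1+\mathcal W^{1/2}).
\end{align*}
Since $\mathcal W$ is finite by \eqref{reg}, we get $\mathcal W\le C(N,\tau)$. Together with \eqref{U2}, this proves \eqref{sec}.
\end{pf}

\subsection{Estimates at small scales}

In this subsection $\lambda,\Lambda,\chi$ and $\tau$ are fixed.

\begin{definition}\label{sc}
{\rm A weak solution $(\rho,u)$ of \eqref{app} on $[0,\infty)$ with $J=I$ is \emph{self-consistent}, with parameters $\eta,R_0\in(0,1)$, if it satisfies \eqref{en} and \eqref{sec} with $N=\Lambda$, and
\[
\rho(0,a)=\rho_{\theta(a)}(a),\qquad\theta(a)=\vartheta(a)\chi(|\Gamma(a)|_H)\quad\text{a.e.},
\]
for some $\vartheta:\T\to[0,1]$ satisfying \eqref{bmo}.}
\end{definition}

For such a solution and a.e. $t$,
\begin{equation}\label{ell}
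-\mu_*\Delta u-\dv(2mDu)+\na P=f,\qquad (mDu)(\cdot,X(\cdot,a))=\cP(a,\vartheta(a),\Gamma(a)),
\end{equation}
where $f=\rho(h-\dot u)$ is bounded in $H(L^4)$. Unless stated otherwise, the constants below do not depend on the solution, on $\eta$ or on $R_0$.

Consider a sequence of self-consistent solutions, labels $a_j$, radii $r_j$ and numbers $\ve_j\in(0,1]$. With $A_j=A(a_j,r_j)$, assume that
\begin{equation}\label{seq}
|A_j|_H\le K,\qquad \sup_jE(a_j,r_j)/\ve_j<\infty,\qquad r_j^{1/2}/\ve_j\to0 .
\end{equation}
Define
\begin{gather*}
z_j(t,y)=\frac{u_j(t,X_j(t,a_j)+r_jy)-r_jA_j(t)y-c_j(t)}{r_j\ve_j},\qquad w_j=\na z_j,\\
Y_j(t,b)=\frac{X_j(t,a_j+r_jb)-X_j(t,a_j)}{r_j},
\end{gather*}
where $c_j(t)$ makes the mean of $z_j$ on $B_1$ vanish. The mean of $w_j$ on $B_1$ also vanishes. Summing over dyadic radii gives
\begin{equation}\label{growth}
\|w_j\|_{H(L^2(B_s))}\le Cs^{5/4}\qquad(s\ge1).
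\end{equation}
Let $\Phi_j'=A_j\Phi_j$, $\Phi_j(0)=I$. Then $\det\Phi_j=1$ and $|\Phi_j^{\pm1}|\le L_K/4$, where $L_K=4e^{K/\sqrt\beta}$.

For any constants $\bar\vartheta_j\in[0,1]$, equation \eqref{ell} becomes
\begin{equation}\label{resc}
-\mu_*\Delta z_j-2\dv S_j+\na p_j=f_j,\qquad f_j\to0\ \text{ in }H(L^4_{\rm loc}),
\end{equation}
where, with $a=a_j+r_jb$,
\begin{equation}\label{Sj}
S_j\circ Y_j(b)=\ve_j^{-1}\big[\cP\big(a,\vartheta_j(a),A_j+\ve_jw_j\circ Y_j(b)\big)-\cP(a_j,\bar\vartheta_j,A_j)\big].
\end{equation}
Let $\mathcal S_0$ be the set of Schwartz functions whose Fourier transform has compact support in $\R^2\setminus\{0\}$.

\begin{lemma}\label{cacc}
Assume \eqref{seq}.

{\rm(i)} If $\ve_jz_j\to0$ in $H(L^2_{\rm loc})$, then $Y_j-\Phi_j\to0$ and $Y_j^{-1}-\Phi_j^{-1}\to0$ in $L^\infty_{\rm loc}(\R^2)$, uniformly in $t\ge0$.

{\rm(ii)} Suppose that $\int w_j\varphi\,dy\to0$ in $H$ for every $\varphi\in\mathcal S_0$. Then for every $s\ge1$,
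\[
\limsup_j\frac{e(a_j,sr_j)}{\ve_j}\le C_K\limsup_j\frac{\chi(|A_j|_H)\,\osc\big(\vartheta_j;B(a_j,2L_Ksr_j)\big)}{\ve_j}.
\]
The constant $C_K$ depends neither on $s$ nor on the supremum in \eqref{seq}.
\end{lemma}

\begin{pf}
(i) By \eqref{meyers}, $\ve_jw_j$ is bounded in $H(L^p_{\rm loc})$ with $p>2$. Interpolation gives $\ve_jz_j\to0$ in $H(L^\infty_{\rm loc})$, hence in $L^1(0,\infty;L^\infty_{\rm loc})$. Now
\[
\partial_tY_j=A_jY_j+\ve_j\big(z_j(t,Y_j)-z_j(t,0)\big).
\]
The claim follows from Duhamel's formula and a continuity argument, applied forward and backward along each trajectory.

(ii) By \eqref{growth}, $(1+|y|)^{-3/2}w_j$ is bounded in $H(L^2(\R^2))$. Compactly supported $L^2$ functions with mean zero can be approximated by elements of $\mathcal S_0$ in the norm $\|(1+|y|)^{3/2}\cdot\|_{L^2}$. Indeed, the only distributions in $H^{-3/2}(\R^2)$ supported at the origin are multiples of the Dirac mass. Since $w_j$ has mean zero on $B_1$, it follows that $\int w_j\varphi\to0$ in $H$ for every compactly supported $\varphi\in L^2$. On any disc the map $w_j(t)\mapsto z_j(t)$ is compact in $L^2$, hence a norm limit of finite rank maps. Therefore $z_j\to0$ in $H(L^2_{\rm loc})$, and (i) applies.

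We may assume that the right side of the claimed inequality is finite. Let $\phi$ be a cutoff equal to $1$ on $B_{L_Ks}$ and supported in $B_{2L_Ks}$, and put $\phi_j=\phi\circ\Phi_j^{-1}$. Let $\bar\vartheta_j$ be the mean of $\vartheta_j$ on $B(a_j,2L_Ksr_j)$. Write $z_j=\na^\perp\psi_j$ with $\psi_j$ of mean zero on $B_1$.

We test \eqref{resc} with $e^{\beta t}\na^\perp(\phi_j^2\psi_j)$. The terms in which a derivative falls on $\phi_j$ contain $z_j$ or $\psi_j$, so they tend to zero. Thus
\[
\int_0^\infty\!\!\int e^{\beta t}\phi_j^2\big(\mu_*|w_j|^2+2S_j:w_j\big)dy\,dt\to0 .
\]
Change variables by $Y_j$. By (i), we may replace $\phi_j\circ Y_j$ with $\phi$. In \eqref{Sj}, add and subtract $\cP(a,\vartheta_j(a),A_j)$. Lemma \ref{mono} applies to the first difference. The second has $H$ norm at most
\[
\ell K\chi(|A_j|_H)|\vartheta_j(a)-\bar\vartheta_j|+Cr_j|b|.
\]
Young's inequality now gives
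\[
\int\phi^2|w_j\circ Y_j|_H^2\,db\le C\frac{K^2\chi(|A_j|_H)^2}{\ve_j^2}\int\phi^2|\vartheta_j(a_j+r_jb)-\bar\vartheta_j|^2db+o(1).
\]
For large $j$ the left side dominates $\|w_j\|_{H(L^2(B_s))}^2$. Dividing by $s^2$ proves (ii).
\end{pf}

Arguing by contradiction from part (i), with $\ve_j=E(a_j,r_j)+r_j^{1/4}$, we obtain the following. If $|A(a,r)|_H\le K$, and $r$ and $E(a,r)$ are small enough in terms of $K$, then for a.e. $b$ and all $t$,
\begin{equation}\label{flow}
\begin{aligned}
|b-a|\le r/L_K&\ \Longrightarrow\ |X(t,b)-X(t,a)|\le r/2,\\
|X(t,b)-X(t,a)|\le r/2&\ \Longrightarrow\ |b-a|\le L_Kr .
\end{aligned}
\end{equation}

\begin{lemma}\label{dec}
For each $K$ there are $\ve_K,C_K>0$ such that $|A(a,r)|_H\le K$ and $E(a,r)\le\ve_K$ imply
\[
e(a,r)\le\tfrac14E(a,r)+C_K\big(r^{1/2}+\varsigma(a,r)\big),
\]
where $\varsigma(a,r)=\eta\min\{1,r/R_0\}$ if $|A(a,r)|_H\le\Lambda$, and $\varsigma(a,r)=0$ otherwise.
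\end{lemma}

\begin{pf}
If not, there is a sequence satisfying \eqref{seq} with
\[
\ve_j=E(a_j,r_j)\to0,\qquad \varsigma(a_j,r_j)/\ve_j\to0,\qquad e(a_j,r_j)\ge\ve_j/4 .
\]
Lemma \ref{cacc}(i) applies. By \eqref{bmo}, the right side in Lemma \ref{cacc}(ii) is zero. So we reach a contradiction once we show that $\int w_j\varphi\to0$ in $H$ for $\varphi\in\mathcal S_0$.

We linearize \eqref{Sj}, taking for $\bar\vartheta_j$ the mean of $\vartheta_j$ on $B(a_j,r_j)$. If $|A_j|_H\le\Lambda$, then $\ve_j^{-1}(\vartheta_j(a_j+r_j\cdot)-\bar\vartheta_j)\to0$ in $L^2_{\rm loc}$. If $|A_j|_H>\Lambda$, then $\cP$ and its derivative vanish at $A_j$ for all $(a,\vartheta)$. The Taylor remainder in $\Gamma$ is at most $C\ve_j|w_j\circ Y_j|_H^2$. In both cases, therefore,
\begin{equation}\label{lin}
S_j\circ Y_j=\bar m_j\sym(w_j\circ Y_j)+n_j\sym A_j+o(1)\quad\text{in }L^1_{\rm loc}(\R^2;H).
\end{equation}
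Here $\bar m_j\ge0$ is a constant, and $n_j(b)=\langle\xi_j,w_j\circ Y_j(b)\rangle_H$ is a scalar that does not depend on time. The element $\xi_j\in H$ is the gradient of $\Gamma\mapsto m_0(a_j,\bar\vartheta_j\chi(|\Gamma|_H))$ at $A_j$. By \eqref{chi},
\begin{equation}\label{xi}
|\xi_j|_H\le C,\qquad |\xi_j|_H|A_j|_H\le\mu_*/4 .
\end{equation}

By a diagonal argument, all these local convergences hold on discs $B_{s_j}$ with $s_j\to\infty$ slowly. We set $n_j=0$ outside $B_{s_j}$. On these discs our bounds grow polynomially, by \eqref{growth}. Hence we may use Schwartz test functions: cutting them, or their stream functions, off near $|y|=s_j/L_K$ causes errors $o(1)$.

Let $\Pi$ be the orthogonal projection of $L^2(\R^2;\R^{2\times2})$ onto gradients of divergence-free fields. It is a Fourier multiplier, whose symbol $\hat\Pi(k)$ is the projection onto $k^\perp\otimes k$. For matrix-valued $\varphi\in\mathcal S_0$, we test \eqref{resc} with the field whose gradient is $\Pi\varphi$. Put $\mu_j=\mu_*+\bar m_j$. By \eqref{lin} and Lemma \ref{cacc}(i),
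\begin{equation}\label{star}
\int w_j(t):\varphi\,dy=-\frac2{\mu_j}\int n_j(b)\sym A_j(t):(\Pi\varphi)(\Phi_j(t)b)\,db+o(1)\quad\text{in }H.
\end{equation}
This remains true if $\varphi$ depends on $j$ and $t$ within a bounded subset of $\mathcal S_0$. By this we mean a bounded set of Schwartz functions with spectra in a fixed annulus.

Let $\psi\in\mathcal S_0$ be scalar. By the definition of $n_j$ and \eqref{star},
\[
\int n_j\psi\,db=\int_0^\infty e^{\beta t}\int w_j(t):\xi_j(t)\,\psi(\Phi_j(t)^{-1}y)\,dy\,dt+o(1)=\int n_j\,\mathcal L_j\psi\,db+o(1),
\]
where $\mathcal L_j$ is the Fourier multiplier with symbol
\[
-\frac2{\mu_j}\int_0^\infty e^{\beta t}\sym A_j(t):\hat\Pi\big(\Phi_j(t)^{-T}k\big)\xi_j(t)\,dt .
\]
By \eqref{xi} this symbol has modulus at most $1/2$, however large the distortion $\Phi_j$ is. Its derivatives are bounded on each annulus, uniformly in $j$. We may therefore replace $\psi$ by $(1-\mathcal L_j)^{-1}\psi$. This gives $\int n_j\psi\to0$, uniformly on bounded subsets of $\mathcal S_0$. Inserting this in \eqref{star} shows that $\int w_j:\varphi\to0$ in $H$.
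\end{pf}

\begin{lemma}\label{pers}
For each $K\ge\Lambda$ there are $\bar\ve_K,c_K\in(0,1/4)$ with the following property. Let $\ve\le\bar\ve_K$, $r\le c_K\ve^2$, $|A(a,r)|_H\le K$ and $E(a,r)\le\ve$. Suppose that either $\eta\le c_K\ve$ or $|A(a,r)|_H\ge\Lambda+1$. Then for all $s=2^{-i}r$, $i\ge0$,
\[
|A(a,s)|_H\le\max\{|A(a,r)|_H,\Lambda\}+1,\qquad E(a,s)\le\min\{\ve,\,C(K,r,R_0)s^{1/4}\}.
\]
Moreover \eqref{flow} holds at each of these scales, with $L_{K+1}$ in place of $L_K$.
\end{lemma}

\begin{pf}
We argue by induction on $i$. As long as $|A|_H\le K+1$ and $E\le\ve$, Lemma \ref{dec} and \eqref{half} give
\begin{equation}\label{iter}
E(a,s/2)\le2^{-1/4}E(a,s)+2C_{K+1}\big(s^{1/2}+\varsigma(a,s)\big).
\end{equation}
If $c_K$ is small and $\varsigma\le c_K\ve$, this preserves $E\le\ve$.

Along any run of consecutive scales with $|A|_H>\Lambda$ we have $\varsigma=0$. The sum of $E$ over the run is then at most $C\ve$. By \eqref{half}, $A$ changes by at most $1/2$ during the run, provided $\bar\ve_K$ is small. A run starts either at $s=r$ or with $|A|_H\le\Lambda+2\ve$. This gives the bound on $A$. If $|A(a,r)|_H\ge\Lambda+1$, the first run never ends, so no condition on $\eta$ is needed.

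Finally $\varsigma\le s^{1/2}/R_0$, so \eqref{iter} gives the decay $s^{1/4}$. Decreasing $\bar\ve_K$ ensures \eqref{flow}.
\end{pf}

The last lemma of this subsection shows that most particles reach the regime of Lemma \ref{pers}.

\begin{lemma}\label{entry}
There are $C_1,C_2$ with the following property. Let $K\ge1$, let $I_j\to\infty$ be integers, and take self-consistent solutions with a common $\eta$. Then there are dyadic numbers $r_j\ge2^{-I_j}$ with $r_j\to0$, and sets $G_j$ with $|\T\setminus G_j|\le C_1K^{-2}+o(1)$, such that, uniformly for $a\in G_j$,
\[
|A(a,r_j)|_H\le K,\qquad E(a,r_j)\le C_2\eta\,1_{\{|A(a,r_j)|_H\le\Lambda\}}+o(1).
\]
\end{lemma}

\begin{pf}
Put $\mathcal N_j(a)^2=\int_0^\infty e^{\beta t}M(|\na u_j|^2)(t,X_j(t,a))\,dt$. By \eqref{sec},
\[
\int\mathcal N_j^2\,da\le C\int_0^\infty e^{\beta t}\|\na u_j\|_4^2\,dt\le C_1.
\]
Let $\Delta_l$ be the Littlewood-Paley projections. Since $\sum_l\|\Delta_l\na u_j\|_{H(L^2)}^2\le C$, there is an integer $i_j\in[I_j/2,I_j]$ for which
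\[
q_j(a)^2:=\sum_{|l-i_j|\le\sqrt{I_j}}\big|(M\Delta_l\na u_j)(\cdot,X_j(\cdot,a))\big|_H^2
\]
satisfies $\int q_j^2\,da\le CI_j^{-1/2}$. Set $r_j=2^{-i_j}$ and $G_j=\{\mathcal N_j\le K,\ q_j\le I_j^{-1/8}\}$. These sets have the stated measure.

Take any $a_j\in G_j$. Then $|A(a_j,r)|_H\le K$ and $e(a_j,r)\le K$ for all $r$, so \eqref{seq} holds with $\ve_j=1$. For $\varphi\in\mathcal S_0$ and large $j$ we have $|\int w_j\varphi|_H\le C_\varphi q_j(a_j)\to0$. Thus Lemma \ref{cacc}(ii) applies.

Along a subsequence with $|A_j|_H\le\Lambda$, we use that lemma with $\Lambda$ in place of $K$. By \eqref{bmo}, $\limsup e(a_j,sr_j)\le C_\Lambda C_*\eta$ for each $s\ge1$. Along a subsequence with $|A_j|_H>\Lambda$, the limit is zero. In the supremum defining $E$, dyadic $s$ suffice up to a constant factor, and large $s$ contribute at most $Ks^{-1/4}$. The claim follows.
\end{pf}

\subsection{Stability of Lipschitz solutions}

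\begin{lemma}\label{stab}
Let $(\rho,u,P)$ and $(\rho',u',P')$ solve \eqref{app} with $J=I$ on $[0,T']$, $T'\le T$, the second solution being smooth. Suppose that
\[
\mathfrak g=1+\|\na u\|_\infty^2+\|P\|_\infty^2+\|\dot u\|_{H^1}^2+\|\na u'\|_\infty^2
\]
satisfies $\int_0^{T'}\mathfrak g\,dt\le B$. Then $\|u'-u\|_{L^2(0,T';L^2)}\le C(B,T)\,d_0$, where $d_0=\|\rho'(0)-\rho(0)\|_\infty$.
\end{lemma}

\begin{pf}
The flows $X,X'$ and the map $\Psi=X'\circ X^{-1}$ preserve measure and are bi-Lipschitz, with constants depending on $B$ and $T$. Set
\[
z=u\circ\Psi^{-1},\qquad V=Qz,\qquad w=u'-z+V,\qquad d=\|X'-X\|_{H^1}.
\]
Then $\dv w=0$ and $(\partial_t+u'\cdot\na)z=\dot u\circ\Psi^{-1}$. Moreover
\[
\|z-u\|_2+\|\dv z\|_2+\|V\|_{H^1}\le C\mathfrak g^{1/2}d .
\]
Since $\partial_t(X'-X)=(w-V)\circ X'$, we have $d'\le C\|w\|_{H^1}+C\mathfrak g^{1/2}d$.

Next, $V_t=Q\partial_t(z-u)$, so by \eqref{Qid}
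\[
V_t=Q(\dot u\circ\Psi^{-1}-\dot u)-Q\big((u'-u)\cdot\na z+(z-u)\cdot\na u+u\dv z\big).
\]
The second term, and also $u'\cdot\na V$, is bounded in $L^2$ by $C\mathfrak g(\|w\|_2+d)$. The first term is bounded in $L^{4/3}$ by $C\|X'-X\|_4\|\na\dot u\|_2\le C\mathfrak g^{1/2}d$. Here we used the inequality $|k(x)-k(y)|\le C|x-y|(M|\na k|(x)+M|\na k|(y))$ with $k=\dot u$.

Testing the equation of $u$ with $w\circ\Psi$ gives, for $\sigma=2\mu(\rho)Du-PI$,
\[
\int\big(\rho(\dot u-h)\big)\circ\Psi^{-1}\cdot w+\int(\sigma\na\Psi^T)\circ\Psi^{-1}:\na w=0 .
\]
We subtract this from the equation of $u'$ tested with $w$. Note that $\|\rho'-\rho\circ\Psi^{-1}\|_\infty=d_0$ and
\[
\big\|2\mu(\rho')Dz-(P\circ\Psi^{-1})I-(\sigma\na\Psi^T)\circ\Psi^{-1}\big\|_2\le C\mathfrak g^{1/2}(d+d_0).
\]
By Young's inequality,
\[
\frac d{dt}\Big(\int\rho'|w|^2+d^2\Big)+\mu_*\|\na w\|_2^2\le C\mathfrak g\big(\|w\|_2^2+d^2+d_0^2\big).
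\]
Gronwall's inequality gives $\|w\|_2+d\le Cd_0$. Since $u'-u=w-V+(z-u)$, the lemma follows.
\end{pf}

\section{Proof of Theorem \ref{main}}\label{s4}

{\it Step 1. Choice of constants.}
Choose smooth $(\rho^\flat,u^\flat)$ within $\delta/2$ of $(\tilde\rho_0,\tilde u_0)$, with $\dv u^\flat=0$ and $0<\rho_-\le\rho^\flat\le\rho_+=\bar\rho$. We choose the remaining constants in the following order.

\begin{enumerate}
\item Take $\lambda$ and $\tau$ with $\bar\rho C_0\lambda^{-2}+C_0\sqrt\tau\le\delta/8$. Then fix $\chi$ and $\Lambda$ as in \eqref{chi}.
\item Put $K_0=\Lambda+4$ and $\ve_0=\bar\ve_{K_0}/4$. Take $\eta\le c_{K_0}\ve_0$ with $C_2\eta\le\ve_0/2$.
\item Take $K\ge K_0$ with $\bar\rho C_*e^{1/\eta}C_1K^{-2}\le\delta/16$. Put $\ve_1=\min\{\ve_0,\bar\ve_{K+3}/4\}$.
\item Let $R$ be a small dyadic number, to be fixed in Step 3, and put $R_0=R/L_{K+4}$.
\end{enumerate}

Let $\gamma:[0,\infty)^2\to[0,1]$ be continuous, equal to $0$ on $\mathcal C$ and to $1$ outside $\mathcal O$, where
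\begin{align*}
\mathcal C&=\big([0,\Lambda+2]\times[0,\ve_0]\big)\cup\big([0,K+1]\times[0,\ve_1]\big),\\
\mathcal O&=\big([0,\Lambda+3)\times[0,2\ve_0)\big)\cup\big([0,K+2)\times[0,2\ve_1)\big).
\end{align*}
To a velocity field we associate, by \eqref{exc} and Lemma \ref{cut}, the functions
\begin{equation}\label{feed}
g(a)=\gamma\big(|A(a,R)|_H,E(a,R)\big),\qquad \vartheta=\vartheta[g],\qquad\theta=\vartheta\,\chi(|\Gamma|_H).
\end{equation}

{\it Step 2. For each $R$ there is a self-consistent solution satisfying \eqref{feed}.}
We first solve \eqref{app} on $(0,n)$ with $J=J_n$. Fields are extended by zero for $t>n$. Given a divergence-free $w\in L^2(0,n;L^2)$, let $v=J_nw$, let $X$ be its flow, and define $\theta$ by \eqref{feed}. Put $\rho=\rho_\theta\circ X^{-1}$ and solve the linear problem
\[
\rho(u_t+v\cdot\na u)-\mu_*\Delta u+\na P=\dv\big(2J_n(mDJ_nu)\big)+\rho h,\qquad \dv u=0,\quad u(0)=0 .
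\]
Galerkin's method, with the test functions $u$ and $u_t$, gives a unique solution. It satisfies $\sup_t\|u\|_2^2\le C_0$. It is bounded in $H^1L^2\cap L^2H^2$ in terms of $n$ and $\|w\|_{L^2L^2}$. The coefficients depend continuously on $w$. So $w\mapsto u$ is a continuous compact map of a ball of $L^2L^2$ into itself, and Schauder's theorem gives a fixed point $u_n$.

For this fixed point, $\theta_n$ and $\rho_n$ are Lipschitz, and $u_n$ vanishes near $t=0$. Differentiating the equation in time and using Stokes regularity gives \eqref{reg}. If $m(0,a)\neq0$, then $\theta_n(a)>0$, so $|\Gamma_n(a)|_H<\Lambda$. Hence \eqref{en} and \eqref{sec} hold with $N=\Lambda$, uniformly in $n$.

In particular, $u_n$ is bounded in $L^\infty H^1$, and $\partial_tu_n$ in $L^2L^2$ locally in time. Along a subsequence, $u_n\to u$ in $C_{\rm loc}([0,\infty);L^2)$, $\na u_n\rightharpoonup\na u$ in $H(L^2)$, and $\vartheta_n\to\vartheta$ uniformly. Let $X$ and $\Gamma$ correspond to $u$. By Lemma \ref{DL}, in $L^2(\T;H)$,
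\[
\Gamma_n\rightharpoonup\Gamma,\qquad (J_n\na u)\circ X_n\to\Gamma,\qquad \|\Gamma_n-\Gamma\|\le\|\na(u_n-u)\|_{H(L^2)}+o(1).
\]

Test the momentum equation with $e^{\beta t}(u_n-u)$. The terms containing $\dot u_n$ and $h$ tend to zero by \eqref{sec}. Since $\cP(\cdot,\vartheta_n,\Gamma)$ converges strongly, we obtain
\[
\mu_*\|\na(u_n-u)\|_{H(L^2)}^2+2\int\big\langle\cP(a,\vartheta_n,\Gamma_n)-\cP(a,\vartheta_n,\Gamma),\Gamma_n-\Gamma\big\rangle_H\,da\to0 .
\]
By Lemma \ref{mono}, $\na u_n\to\na u$ in $H(L^2)$ and $\Gamma_n\to\Gamma$ strongly.

Consequently $A(\cdot,R)$ and $E(\cdot,R)$ converge in measure, so \eqref{feed} passes to the limit. Also $\rho_n\to\rho_\theta\circ X^{-1}$ in measure. Thus the limit solves \eqref{app} with $J=I$, and it is self-consistent.

{\it Step 3. The density is changed only on a small set.}
Apply Lemma \ref{entry} to the solutions of Step 2 with $R=2^{-j}$. Let $j$ be large and $a\in G_j$.

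If $|A(a,r_j)|_H\le\Lambda+1$, then $E(a,r_j)\le\ve_0$, and we apply Lemma \ref{pers} with $K_0$ and $\ve_0$. Otherwise $E(a,r_j)\le\ve_1$, and we apply it with $K+3$ and $\ve_1$. In both cases $(|A(a,R)|_H,E(a,R))\in\mathcal C$, so $g(a)=0$.

Hence $\|g\|_1\le C_1K^{-2}+o(1)$. By \eqref{en}, $|\{|\Gamma|_H>\lambda\}|\le C_0\lambda^{-2}$. In view of \eqref{mass} and Step 1, we can fix $R$ so that
\begin{equation}\label{small}
\|\rho_\theta-\rho^\flat\|_1+C_0\sqrt\tau\le\delta/4 .
\end{equation}
We also take $R\le\min\{c_{K_0},c_{K+3}\}\ve_1^2$. From now on constants may depend on $R$.

{\it Step 4. H\"older regularity.}
Let $\mathcal U=\{\vartheta>0\}$, which is open. By Lemma \ref{cut}, each $b\in\mathcal U$ lies within distance $R_0$ of a label $a$ with $g(a)<1$, that is, with $(|A(a,R)|_H,E(a,R))\in\mathcal O$. Countably many such labels suffice to cover $\mathcal U$. By \eqref{flow}, for a.e. $b\in\mathcal U$ we have $|X(t,b)-X(t,a)|\le R/2$ for all $t$. Therefore
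\[
E(b,R/2)\le2E(a,R),\qquad |A(b,R/2)-A(a,R)|_H\le2E(a,R).
\]
So one of the following holds at the scale $R/2$:
\[
|A|_H\le K_0\ \text{ and }\ E\le4\ve_0,\qquad\text{or}\qquad K_0<|A|_H\le K+3\ \text{ and }\ E\le4\ve_1 .
\]
In either case Lemma \ref{pers} applies. It gives $E(b,r)\le Cr^{1/4}$, and \eqref{flow} with $L=L_{K+4}$, for all dyadic $r\le R/2$.

By the first line of \eqref{flow},
\[
\avg_{B(b,r/L)}|\Gamma-A(b,r)|_H^2\le L^2e(b,r)^2\le Cr^{1/2}\qquad\text{for a.e. }b\in\mathcal U .
\]
Campanato's telescoping argument shows that $\Gamma$ has a representative satisfying
\[
|\Gamma(b)-\Gamma(b')|_H\le C|b-b'|^{1/4}\qquad\text{for }b,b'\in\mathcal U .
\]
Since $\vartheta$ is Lipschitz and vanishes outside $\mathcal U$, both $\theta$ and $\rho_\theta$ belong to $C^{1/4}(\T)$.

By the second line of \eqref{flow}, $\operatorname{dist}(b,b')\le C\operatorname{dist}(X(t,b),X(t,b'))$ for a.e. $b\in\mathcal U$ and a.e. $b'\in\T$. Outside $\mathcal U$ we have $\rho_\theta=\rho_*$. Thus $\sup_t\|\rho(t)\|_{C^{1/4}}<\infty$. By \eqref{schauder}, \eqref{en} and \eqref{sec},
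\begin{equation}\label{lip}
\int_0^\infty e^{3\beta t}\big(\|\na u\|_{C^{1/4}}^2+\|P\|_{C^{1/4}}^2\big)dt<\infty .
\end{equation}

{\it Step 5. Smooth solutions.}
Let $(\rho^k,u^k)$ be the local smooth solution of \eqref{app} with $J=I$ and $\rho^k(0)=J_k\rho_\theta$. These initial densities are bounded in $C^{1/4}$ and converge uniformly to $\rho_\theta$. Put $B=\int_0^\infty e^{\beta t}\|\na u\|_\infty^2dt$. Let $t_k$ be the supremum of the times $t$ up to which the smooth solution exists and
\[
\int_0^te^{\beta s}\|\na u^k\|_\infty^2\,ds\le B+1 .
\]

On $[0,t_k)$ the flows are uniformly bi-Lipschitz, so $\rho^k$ is bounded in $C^{1/4}$. Lemma \ref{second} applies with $N^2=B+1$. By \eqref{schauder},
\begin{equation}\label{lipk}
\int_0^{t_k}e^{3\beta t}\|\na u^k\|_{C^{1/4}}^2\,dt\le C,
\end{equation}
uniformly in $k$. For fixed $T$, Lemma \ref{stab} gives $u^k-u\to0$ in $L^2(0,\min\{t_k,T\};L^2)$. Interpolating with \eqref{lip} and \eqref{lipk}, we get $\na u^k-\na u\to0$ in $L^2(0,\min\{t_k,T\};L^\infty)$. Hence
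\[
\limsup_{k\to\infty}\int_0^{t_k}e^{\beta t}\|\na u^k\|_\infty^2\,dt\le B+Ce^{-2\beta T}.
\]
For large $T$ the right side is less than $B+1$. By Lemma \ref{local}, $t_k=\infty$ for all large $k$.

Fix such a $k$ with $\|J_k\rho_\theta-\rho_\theta\|_1\le\delta/4$, and set
\[
(\rho_0,u_0)=(\rho^k(\tau),u^k(\tau)).
\]
Since $h=0$ for $t\ge\tau$, the pair $(\rho^k,u^k)(\cdot+\tau)$ is a global smooth solution of \eqref{NS}. It satisfies \eqref{decay}, by \eqref{lipk} and the transport equation. By \eqref{close} and \eqref{small}, its data lie within $\delta/2$ of $(\rho^\flat,u^\flat)$, hence within $\delta$ of $(\tilde\rho_0,\tilde u_0)$. This proves Theorem \ref{main}.\hfill$\Box$

\end{document}
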